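\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\new}{{\rm new}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}
\newcommand{\substep}[1]{\medskip\noindent\textit{Substep #1. }}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\title[Bounded non-Lipschitz minimizers in dimension five]{Bounded non-Lipschitz minimizers of integral functionals with $(p,q)$-growth in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider autonomous scalar integral functionals
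$$
\mathcal F[u]:=\int_\Omega F(\nabla u)\,dx
$$
with a smooth convex integrand of controlled $(p,q)$-growth. For every $n\geq5$, $p>1$ and $q\geq c_0p$, where $c_0$ is an absolute constant, we construct such an integrand and a bounded local minimizer which is not locally Lipschitz and does not belong to $W^{1,q}_{\rm loc}$. Hence the condition $\frac1p-\frac1q\leq\frac1{n-1}$, which is optimal for local boundedness, fails to imply gradient bounds already in dimension five. The proof is based on barriers whose stress concentrates near a set of codimension two.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the limits of Lipschitz regularity for scalar local minimizers of
\begin{equation}\label{eq:int}
w\mapsto\mathcal F(w;\Omega):=\int_\Omega F(\nabla w)\,dx,\qquad \Omega\subset\R^n.
\end{equation}
The integrands we deal with have $(p,q)$-growth in the sense of Marcellini \cite{Mar89,Mar91}. We use the non-degenerate case of the hypotheses in \cite{BM20,BS24}.

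\begin{assumption}\label{ass}
The exponents satisfy $1<p\leq q<\infty$, the integrand $F$ belongs to $C^2(\R^n)$, and there are $0<\nu\leq\Lambda<\infty$ such that for all $z,\xi\in\R^n$
\begin{equation*}
\begin{cases}
\nu(1+|z|^2)^\frac p2\leq F(z)\leq\Lambda(1+|z|^2)^\frac q2,\\
\nu(1+|z|^2)^\frac{p-2}2|\xi|^2\leq\langle\partial^2F(z)\xi,\xi\rangle\leq\Lambda(1+|z|^2)^\frac{q-2}2|\xi|^2.
\end{cases}
\end{equation*}
\end{assumption}

\begin{definition}
A function $u\in W^{1,1}_{\rm loc}(\Omega)$ is a local minimizer of \eqref{eq:int} if $\mathcal F(u;\Omega')$ is finite and does not exceed $\mathcal F(u+\varphi;\Omega')$, whenever $\Omega'\Subset\Omega$ is open and $\varphi\in W^{1,1}(\Omega)$ has compact support in $\Omega'$.
\end{definition}

Improving on \cite{Mar91,BM20}, Bella and Sch\"affner \cite{BS20,BS24} proved that local minimizers are locally Lipschitz if $n\geq3$ and $\frac qp<1+\frac2{n-1}$. Local boundedness holds under the Sobolev-type condition
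\begin{equation}\label{eq:sob}
\frac1p-\frac1q\leq\frac1{n-1},
\end{equation}
by a theorem of Hirsch and Sch\"affner \cite{HS21}, which matches the unbounded minimizers of Giaquinta and Marcellini \cite{Gia87,Mar91}. Condition \eqref{eq:sob} puts no restriction on $q$ when $p\geq n-1$. Whether a condition of this type also yields Lipschitz regularity was asked in \cite{BS20,MR21}; see the discussion in \cite{AT22}. Two facts point towards a positive answer. Bounded minimizers are Lipschitz if $q<p+2$ (see \cite{BF,AT21} for the precise hypotheses), so that \eqref{eq:sob} does suffice when $n$ is large compared to $p^2$. Moreover, for orthotropic integrands $\sum_i|z_i|^{p_i}$ with $p_i\geq2$, bounded minimizers are Lipschitz without any further restriction on the exponents \cite{BB20}.

Our main result gives a negative answer in every dimension $n\geq5$.

\begin{theorem}\label{T:1}
There is an absolute constant $c_0<\infty$ with the following property. Let $n\geq5$, $p>1$ and $q\geq c_0p$. Then there exist $F\in C^\infty(\R^n)$ satisfying Assumption~\ref{ass}, a ball $\Omega\subset\R^n$ centered at the origin, and a local minimizer $u\in L^\infty(\Omega)\cap W^{1,p}(\Omega)$ of \eqref{eq:int} such that
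$$
u\notin W^{1,q}(\Omega')\qquad\mbox{and}\qquad u\notin C^{0,1-\frac1q}(\Omega')
$$
for every open set $\Omega'\subset\Omega$ which meets $\{x_1=x_2=x_3=x_4=0\}$. In particular, $\nabla u$ is not locally bounded.
\end{theorem}

\begin{remark}
For $p\geq n-1$ the exponents in Theorem~\ref{T:1} satisfy \eqref{eq:sob}. For $p>n$ the minimizer belongs to $C^{0,1-\frac np}$, so it can be H\"older continuous with any prescribed exponent below one. Thus, for $n\geq5$, a bound on the ratio $\frac qp$ as in \cite{BS20,BS24} is necessary however large $p$ is. We do not determine the optimal bound: our constant $c_0$ is very large, and the dimensions $n\leq4$ are not covered.
\end{remark}

\begin{remark}
The closest examples in the literature seem to be those of De Filippis \cite{DF26} and Gmeineder \cite{Gm26}. They found bounded minimizers of autonomous functionals with an unbounded gradient and with a jump, respectively. Their integrands have linear growth and are not covered by Assumption~\ref{ass}. In the superlinear case, the scalar autonomous examples \cite{Gia87,Mar91,Hong} are unbounded and violate \eqref{eq:sob}, while the bounded examples in \cite{ELM04} and \cite{SY02} rely on $x$-dependence and on vector-valued competitors, respectively.
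\end{remark}

Let us explain the strategy. We do not write down the minimizer, but trap it between sub- and supersolutions which are built together with the integrand. Up to the term $(1+|z|^2)^{p/2}$, the integrand is a regularization of $G(z_1,z_2,z_3,z_4+|z_5|)$, where $G$ is convex and non-decreasing in $z_4$. Because of the corner at $z_5=0$, a very small bending in the variable $x_5$ compensates an error of size $\partial_4G$ in the Euler--Lagrange equation. The problem is thereby reduced to a differential inequality in $\R^4$, and most of the paper is devoted to the following statement.

\begin{proposition}\label{P:1}
There is an absolute constant $c_1\geq1$ such that the following holds for $p>1$, $m:=c_1p$ and all sufficiently large $t_0$. There exist a smooth convex function $G:\R^4\to[0,\infty)$, functions $V_k^-\leq V_k^+$ in $C^\infty(\R^4)$, and numbers $t_k\uparrow\infty$ and $r_k\downarrow0$ with $t_k^{-m}\leq r_k\leq1$, $k\geq0$, with these properties.
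\begin{itemize}
\item[(a)] $\partial_4G\geq0$ and $|\partial^jG(z)|\leq(t_0+4|z|)^m$ for $j=1,2,3$.
\item[(b)] For $V=V_k^\pm$ and $\tau:=\partial_4V$ we have $\tau\geq\frac{t_0}2$, $|\nabla V|\leq2\tau$, $|\nabla^jV|\leq(2\tau)^m$ for $j=2,3$, and
\begin{equation}\label{eq:barrier}
\max\big\{\pm\divv\partial G(\nabla V),\ |\nabla V|^p|\nabla^2V|,\ 1\big\}\leq\partial_4G(\nabla V)\qquad\mbox{in }\R^4.
\end{equation}
\item[(c)] There is a box $U_k=\prod_{i=1}^4[-\ell_i,\ell_i]$ with $0<\ell_i\leq\ell_4=r_k$ on which $V_k^-=V_k^+$ is linear and $\partial_4V_k^\pm=t_k$. For $j\geq k$ we have $V_j^\pm=V_k^\pm$ outside $U_k$, while $|V_j^\pm-V_k^\pm|\leq2r_k$ and $\partial_4V_j^\pm\geq\frac{t_k}2$ in $U_k$.
\end{itemize}
\end{proposition}

Proposition~\ref{P:1} is proved by iteration. At each stage the barriers are linear on a box with sides $\ell_i$, and $G$ is affine near their gradient, with slope $D=\partial_4G$. There is room for perturbations of some amplitude $a$. A thin layer with gradient of size $t$ is compatible with \eqref{eq:barrier} once $t^{p+2}\ll aD$. The task is therefore to increase $aD$ while keeping the quotients $a/\ell_i$ small.

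We use two operations, which depend on a large parameter $K$. The first inserts a planar saddle which is almost homogeneous of degree one, and diverts a part of its flux into the direction $e_4$. Up to small powers of $K$, this multiplies $D$ by $K$ and divides $a$ and two of the lengths $\ell_1,\ell_2,\ell_3$ by $K$. The second operation performs the same construction on the level sets of a function, which are then squeezed together. It increases $aD$, but it also increases two of the quotients $a/\ell_i$. This is compensated by applying the first operation in each of the three coordinate planes of $\R^3$. These three directions, the direction $e_4$ of the flux and the direction $e_5$ of the singular line account for the dimension five.

Designing the integrand along with a singular solution is an idea familiar from \cite{SY02,Mo20}, and ordered pairs of barriers are used to construct solutions in \cite{BDG69,MY24}. Our planar saddle comes from the classical hodograph method; for homogeneous solutions of related planar equations see \cite{Ar86,HZ26}.

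\section{Preliminaries}

\subsection{Notation and elementary tools}

For $\xi\in\R^4$ we write $\xi'=(\xi_1,\xi_2,\xi_3)$ and $\bar\xi=(\xi_2,\xi_3,\xi_4)$. Coordinates in $\R^2$ carry the indices $2$ and $3$. We set $Q:=[-1,1]^4$ and $Q_j:=20^{-j}Q$.

We fix $\chi\in C_c^\infty((-\frac12,\frac12)^4;[0,1])$ with $\chi=1$ near $Q_1$, and $B\in C_c^\infty((-\frac12,\frac12)^4)$ with
\begin{equation}\label{eq:B}
B=\xi_4\mbox{ near }Q_1,\qquad|\nabla B|\leq1,\qquad\partial_4B\geq-\tfrac12,\qquad|\nabla B-e_4|\leq3(1-\partial_4B).
\end{equation}
To obtain $B$, mollify $\max\{-d,\min\{\xi_4,d\}\}$ with $d:=\frac12(\frac13-|\xi|)_+$. The gradient of this function is either $e_4$ or of length at most $\frac12$, and the inequalities in \eqref{eq:B} define a convex set. We put $\chi_j:=\chi(20^j\cdot)$ and $B_j:=20^{-j}B(20^j\cdot)$. These functions are supported in the interior of $Q_j$, and near $Q_{j+1}$ they equal $1$ and $\xi_4$, respectively.

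We also fix $\varrho\in C_c^\infty((-1,1)^3;[0,1])$ with $\varrho=1$ near $[-\frac12,\frac12]^3$ and $|\partial_i\varrho|\leq4$. For $R\geq1$ we choose $k_R\in C_c^\infty((-1,1))$ with
\begin{equation}\label{eq:k}
k_R(\tau)=R\tau\ \mbox{ for }|\tau|\leq\tfrac1{20R},\qquad|k_R|\leq\tfrac1{10},\qquad-\tfrac12\leq k_R'\leq R,\qquad|k_R^{(j)}|\leq c(j)R^j.
\end{equation}
One may take a fixed odd non-decreasing function of $R\tau$, multiplied by a fixed even cut-off function.

Finally, let $\Psi\in C^\infty(\R)$ be convex with $\Psi=0$ on $(-\infty,0]$ and $\Psi'=1$ on $[1,\infty)$. For $\lambda>0$ we define the smooth maximum
$$
f_1\vee_\lambda f_2:=f_1+\lambda\Psi\big(\tfrac{f_2-f_1}\lambda\big)\geq f_1.
$$
It is convex if $f_1$ and $f_2$ are convex. It equals $f_1$ where $f_2\leq f_1$, and it differs from $f_2$ by a constant where $f_2\geq f_1+\lambda$. Its gradient is $(1-\Psi')\partial f_1+\Psi'\partial f_2$, and
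\begin{equation}\label{eq:smax}
\partial^2(f_1\vee_\lambda f_2)=(1-\Psi')\partial^2f_1+\Psi'\partial^2f_2+\lambda^{-1}\Psi''\,(\partial f_2-\partial f_1)\otimes(\partial f_2-\partial f_1).
\end{equation}

\subsection{A planar saddle with almost linear growth}

\begin{lemma}\label{L:saddle}
For every $\gamma\in(0,1)$ there exist $H,\varphi\in C^\infty(\R^2)$ with the following properties. The function $H$ is uniformly convex, its derivatives of order at least two are bounded, and $\divv\partial H(\nabla\varphi)=0$ in $\R^2$. Moreover, $|\nabla\varphi(X)|\to\infty$ as $|X|\to\infty$, and for all $j\geq0$
\begin{equation}\label{eq:saddle1}
|\nabla^j\varphi(X)|\leq c(j,\gamma)(1+|X|)^{1+\gamma-j},\qquad|\nabla^j[\partial^2H(\nabla\varphi)](X)|\leq c(j,\gamma)(1+|X|)^{-j}.
\end{equation}
Finally, $H(\nabla\varphi(X))\leq\frac12$ for $|X|\leq\frac12$, and near the origin
\begin{equation}\label{eq:saddle2}
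\varphi(X)=X_2X_3+O(|X|^3),\qquad H(P)=\tfrac12|P|^2+O(|P|^3).
\end{equation}
\end{lemma}

\begin{proof}
\step 1 A homogeneous solution.

Given $\e>0$, let $\kappa_0>0$ be smooth, even and $1$-periodic, with $\int_0^1\kappa_0=1$ and $\int_0^1\theta(1-\theta)\kappa_0\leq\e$. We consider the Dirichlet eigenvalue problem $-y''=\lambda\kappa_0y$. On $(0,1)$ the first eigenvalue $\lambda_1$ is at least $\frac1\e$, because $y(\theta)^2\leq\theta(1-\theta)\int_0^1(y')^2$. On $(-1,1)$ the first eigenvalue $\lambda_0$ is at most $4$, as the test function $1-|\theta|$ shows. Let $\Theta$ and $y_0$ be the respective positive eigenfunctions, extended to $\R$ by odd reflections. Set $\kappa:=\lambda_0\kappa_0$ and $d:=(\lambda_1/\lambda_0)^{1/2}$, and choose $\e$ so small that $\gamma':=\frac1{d-1}\in(0,\gamma]$.

After a normalization of $y_0$, the curve $\mathbf c:=(y_0,y_0(\cdot-1))$ satisfies
$$
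\det(\mathbf c,\mathbf c')=1,\qquad\mathbf c''=-\kappa\mathbf c,\qquad\mathbf c(\cdot+2)=-\mathbf c.
$$
It has positive curvature and winds once around the origin during the period $4$. Hence it is the unit circle of a norm $\rho$. We use the coordinates $P=\rho\,\mathbf c(\theta)$ and the basis $\mathbf a:=\nabla\rho$, $\mathbf b:=\rho\nabla\theta$, which is dual to $(\mathbf c,\mathbf c')$. Then $\mathbf a'=\kappa\mathbf b$ and $\mathbf b'=-\mathbf a$. Let $H_0:=\frac12\rho^2$ and $U:=\rho^d\Theta(\theta)$. Using $\Theta''=-d^2\kappa\Theta$, we compute
\begin{align*}
\partial^2H_0&=\mathbf a\otimes\mathbf a+\kappa\,\mathbf b\otimes\mathbf b,\qquad\qquad\partial U=\rho^{d-1}(d\,\Theta\,\mathbf a+\Theta'\mathbf b),\\
\partial^2U&=(d-1)\rho^{d-2}\big[d\,\Theta\,(\mathbf a\otimes\mathbf a-\kappa\,\mathbf b\otimes\mathbf b)+\Theta'(\mathbf a\otimes\mathbf b+\mathbf b\otimes\mathbf a)\big].
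\end{align*}
Thus $\det\partial^2U<0$, and the $2\times2$ matrix $(\partial^2H_0)^{-1}\partial^2U$ is trace-free. So is its inverse.

During one period the frame $(\mathbf a,\mathbf b)$ turns once counterclockwise, and $(d\,\Theta,\Theta')$ turns twice clockwise. The homogeneous local diffeomorphism $\partial U$ of $\R^2\setminus\{0\}$ therefore has degree $-1$ and is bijective. Its inverse is the gradient of the Legendre transform $\varphi_0$ of $U$. The function $\varphi_0$ is homogeneous of degree $1+\gamma'$. Away from the origin it is smooth, has no critical points and solves $\divv\partial H_0(\nabla\varphi_0)=0$. Since $\nabla\varphi_0$ is locally bounded, the equation holds weakly in $\R^2$.

\step 2 Regularization.

By mollifying $H_0$ near the origin and gluing, we find a smooth uniformly convex $H$ with $H=H_0$ outside the unit disc. Let $\varphi_R$ minimize $\int H(\nabla\,\cdot\,)$ on $\{|X|<R\}$ with boundary values $\varphi_0$. Testing both equations with $\varphi_R-\varphi_0$ gives
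$$
\|\nabla\varphi_R-\nabla\varphi_0\|_{L^2}\leq c\|(\partial H-\partial H_0)(\nabla\varphi_0)\|_{L^2(\R^2)}<\infty.
$$
By interior regularity for uniformly elliptic equations, a subsequence converges, up to additive constants, to a smooth entire solution $\varphi$ with $\nabla\varphi-\nabla\varphi_0\in L^2(\R^2)$.

The rescalings $R^{-1-\gamma'}\varphi(R\,\cdot)$ solve the equations of the integrands $R^{-2\gamma'}H(R^{\gamma'}\cdot)$, which share the same ellipticity constants. As $R\to\infty$, their gradients converge to $\nabla\varphi_0$ in $L^2_{\rm loc}$, and hence locally uniformly by the interior $C^{1,\alpha}$ estimate. On compact subsets of $\R^2\setminus\{0\}$ they thus eventually stay in a compact subset of $\R^2\setminus\{0\}$, on which the rescaled integrands equal $H_0$. Schauder estimates then bound all their derivatives. This proves \eqref{eq:saddle1} and $|\nabla\varphi|\to\infty$.

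\step 3 Normalization.

We move a point with $\nabla^2\varphi\neq0$ to the origin. We subtract the tangent plane from $\varphi$, shift $H$ accordingly and subtract its tangent plane at zero. A linear change of variables gives $\partial^2H(0)={\rm Id}$, so that $\nabla^2\varphi(0)$ is trace-free. A rotation and a scaling $\varphi\mapsto\lambda^{-1}\varphi(\lambda\,\cdot)$ give \eqref{eq:saddle2}. The bound on $H(\nabla\varphi)$ follows on replacing $(\varphi,H)$ by $(\lambda^{-2}\varphi(\lambda\,\cdot),\lambda^{-2}H(\lambda\,\cdot))$ with small $\lambda$.
\end{proof}

\begin{lemma}\label{L:linear}
In the setting of Lemma~\ref{L:saddle}, let $\mathcal L:=\divv(\partial^2H(\nabla\varphi)\nabla\,\cdot\,)$ and $K\geq4$. Suppose that $f$ is smooth with $|\nabla^jf|\leq(1+|X|)^{-2-j}$ for $j\leq2$, and let $\psi$ solve $\mathcal L\psi=f$ in $\{|X|<K\}$ with zero boundary values. Then
$$
|\nabla^j\psi(X)|\leq c(\gamma)K^\gamma(1+|X|)^{-j}\qquad\mbox{for }|X|\leq\tfrac K2,\ j\leq3.
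$$
\end{lemma}

\begin{proof}
Let $s>1$ be given by $2-\frac2s=\gamma$. By \cite[Theorem~8.16]{GT} and scaling, $\|\psi\|_{L^\infty}\leq cK^{2-2/s}\|f\|_{L^s}\leq cK^\gamma$. The bounds on the derivatives follow from \eqref{eq:saddle1} and Schauder estimates on the disc of radius $\frac12(1+|X|)$ around $X$.
\end{proof}

\section{Concentration of the stress}\label{S:block}

In this section and the next, $\gamma\in(0,\gamma_0]$ and $K\geq K_0(\gamma)$ are parameters, and
$$
N:=K^\gamma.
$$
Constants implicit in $O(\cdot)$ depend only on $\gamma$, and $K_0(\gamma)$ is so large that $N$ is much larger than all of them. We write $A_1\lesssim A_2$ if $A_1\leq N^CA_2$ with an \emph{absolute} constant $C$, and $A_1\approx A_2$ if $A_1\lesssim A_2\lesssim A_1$. The absolute constant $\gamma_0$ is so small that the finitely many powers $N^C$ which occur are less than $K^{1/20}$.

The next lemma is the building block of the construction. We write $\xi=(s,x,y)\in\R\times\R^2\times\R$, where $s$ only plays the role of a parameter, and
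$$
\bar\nabla:=(\nabla_x,\partial_y),\qquad\mathcal E_h[\Phi]:=\divv_{(x,y)}\partial h(\bar\nabla\Phi).
$$

\begin{lemma}\label{L:block}
There exist a convex function $h=h(P,Y):\R^2\times\R\to[0,\infty)$, functions $\Phi^-\leq\Phi^+$ in $C_c^\infty((-\frac12,\frac12)^4)$, and numbers $b\in[2N^3,3N^3]$, $\Sigma\approx K$ and $r\in(0,\frac12)$ with $r\approx1$, such that the following holds.
\begin{itemize}
\item[(i)] $h=0$ on $\{Y\leq1-|P|\}$ and $h(0,b)\lesssim1$. Almost everywhere, $|\partial_Ph|\lesssim1$ and $0\leq\partial_Yh\leq\Sigma$. On $\{|P|<2N^4\}$ the function $h$ is smooth, with $|\partial^jh|\lesssim K^j$ for $j=2,3$.
\item[(ii)] $\Phi^\pm=by$ if $|s|,|y|\leq r$ and $|x_2|,|x_3|\leq\frac rK$. On $\{|P|\leq r,\ |Y-b|\leq\frac rK\}$ the function $h$ is affine, with $\partial_Yh=\Sigma$.
\item[(iii)] $|\nabla\Phi^\pm|\leq\frac12N^4$ and $|\nabla^j\Phi^\pm|\lesssim K^{j-1}$ for $j=2,3$. Moreover, $\partial_y\Phi^\pm\leq b$ and $|\partial_s\Phi^\pm|\lesssim b-\partial_y\Phi^\pm$.
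\item[(iv)] $\pm\mathcal E_h[\Phi^\pm]\leq N^{14}+N^{-1}\partial_Yh(\bar\nabla\Phi^\pm)$.
\end{itemize}
\end{lemma}

\begin{proof}
We modify $\Phi^\pm$ on smaller and smaller boxes, each time raising the maximum of $\partial_y\Phi^\pm$. The integrand is only changed for values of $Y$ above the previous maximum. An inequality which has been verified therefore remains valid outside the current box. We write $\bar B_j:=B_j(s,0,y)$, $\bar\chi_j:=\chi_j(s,0,y)$ and $\bar Q_j:=[-20^{-j},20^{-j}]^2$, and we use the parameters
$$
\delta:=N^{-2},\qquad\e:=N^{-1}\delta^8,\qquad\mu:=\e^5.
$$

\step 1 Inserting the saddle.

Let $H$ and $\varphi$ be as in Lemma~\ref{L:saddle}, and let $H_N$ be the infimal convolution of $H$ with $N^5|\cdot|$. Then $H_N$ is convex and $N^5$-Lipschitz, and $H_N=H$ on $\{|P|<2N^4\}$. The integrand will be
\begin{equation}\label{eq:h}
h(P,Y):=\Psi\Big(\hat h\big(P,K(Y-2N^3)\big)+N^5(Y-1)\Big),
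\end{equation}
where $\hat h$ is convex and $\hat h(P,\hat Y)\geq H_N(P)$, with equality for $\hat Y\leq0$. In particular $h=0$ on $\{Y\leq1-|P|\}$. We start from
$$
\Phi_1:=N^3B+\chi_1\,\rho\,\varphi(x/\rho)+N^3\chi_4(0,x,0)\bar B_4,\qquad\rho=\rho(s,y):=K^{-\bar\chi_3}.
$$
By \eqref{eq:saddle1}, the gradient of the middle term is $O(N\log K)$, hence at most $N^2$. On $Q_4$ this term does not depend on $(s,y)$, and outside $Q_4$ the last term vanishes. With \eqref{eq:B} we obtain
\begin{equation}\label{eq:Phi1}
|\nabla\Phi_1|=O(N^3),\qquad|\partial_s\Phi_1|\leq3(2N^3-\partial_y\Phi_1),\qquad\partial_y\Phi_1\geq\tfrac14N^3\ \mbox{ on }Q_1.
\end{equation}
Outside $Q_1$ we have $\Phi_1=N^3B$ and $\mathcal E_h[\Phi_1]=O(N^{13})$. On $Q_1$ the argument of $\Psi$ in \eqref{eq:h} exceeds one, so that $\mathcal E_h[\Phi_1]=\divv_x\partial H(\nabla_x\Phi_1)$. This vanishes if $x\in\bar Q_5$ and $(s,y)\in\bar Q_3$. At the other points of $Q_1$ we have $|x|\geq20^{-5}$ or $\rho=1$, and thus $\nabla_x^2\Phi_1=O(N^3)$. Hence $|\mathcal E_h[\Phi_1]|\leq N^{14}$ everywhere.

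All further changes take place in $Q_5$, where $\Phi_1=2N^3y+K^{-1}\varphi(Kx)$. There we write
$$
\Phi^\pm=2N^3y+K^{-1}\hat\Phi^\pm(s,X,y),\qquad X:=Kx.
$$
The argument of $\Psi$ in \eqref{eq:h} will stay larger than one in $Q_5$. Thus $\mathcal E_h[\Phi^\pm]=K\mathcal E_{\hat h}[\hat\Phi^\pm]$, where the last expression is computed in the variables $(X,y)$, and $\partial_Yh=N^5+K\partial_{\hat Y}\hat h$. For (iv) it suffices to show
\begin{equation}\label{eq:hat}
\pm\mathcal E_{\hat h}[\hat\Phi^\pm]\leq K^{-1}+N^{-1}\partial_{\hat Y}\hat h(\bar\nabla\hat\Phi^\pm).
\end{equation}

\step 2 Diverting the flux.

We define
$$
\hat h_1(P,\hat Y):=H_N(P)+\delta^{12}\Psi\big(\delta^{-4}\hat Y-1-H_N(P)\big).
$$
This is a convex combination of $H_N$ and $H_N\vee_1(\delta^{-4}\hat Y-1)$. Hence it is convex, and $0\leq\partial_{\hat Y}\hat h_1\leq\delta^8$. Put
$$
A_0:=3\partial_y\bar B_6-1-H(\nabla\varphi),\qquad f:=\partial_y[\Psi'(A_0)].
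$$
Since $|\nabla\varphi|\to\infty$, the function $f$ is supported in $\{|X|=O(1)\}$. It vanishes unless $(s,y)\in\bar Q_6\setminus\bar Q_7$. Let $\psi(s,\cdot,y)$ and $\psi_0$ solve
$$
\mathcal L\psi=-f,\qquad\mathcal L\psi_0=-(1+|X|^2)^{-1}\qquad\mbox{in }\{|X|<K\}
$$
with zero boundary values. Then $\psi_0\geq0$, and Lemma~\ref{L:linear} applies, up to a factor $O(1)$, to $\psi_0$, to $\psi$ and to the derivatives of $\psi$ in $(s,y)$. With $\vartheta(X):=\chi_5(0,X/K,0)$ we set
$$
\hat\Phi^\pm:=\varphi+\vartheta W^\pm,\qquad W^\pm:=3\delta^4\bar B_6+\delta^7\bar B_7+\delta^8\psi\pm\delta^{10}\bar\chi_5\psi_0.
$$
These functions are ordered. Writing $A:=\delta^{-4}\partial_y\hat\Phi^\pm-1-H(\nabla_X\hat\Phi^\pm)$, we have
\begin{equation}\label{eq:three}
\mathcal E_{\hat h_1}[\hat\Phi^\pm]=\divv_X\partial H(\nabla_X\hat\Phi^\pm)+\delta^8\partial_y[\Psi'(A)]-\delta^{12}\divv_X\big[\Psi'(A)\partial H(\nabla_X\hat\Phi^\pm)\big].
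\end{equation}
The last two terms vanish unless $|X|=O(1)$ and $(s,y)\in\bar Q_6$. In that region $A=A_0+O(\delta^3)$ in $C^1$, so their sum is $\delta^8f+O(\delta^{11})$. For the first term we use, with derivatives taken in $X$,
$$
\divv\partial H(\nabla\varphi+\nabla W)=\mathcal LW+O\big(|\nabla W||\nabla^2W|+|\nabla W|^2|\nabla^2\varphi|\big).
$$
If $X/K\in\bar Q_6$, then $\vartheta=1$ near $X$, the terms $\delta^8f$ cancel, and
$$
\pm(1+|X|^2)\,\mathcal E_{\hat h_1}[\hat\Phi^\pm]=\begin{cases}-\delta^{10}+O(\delta^{11}+\delta^{16}N^2)&\mbox{if }(s,y)\in\bar Q_6,\\-\delta^{10}\bar\chi_5+O(\delta^{20}N^2\bar\chi_5^2)&\mbox{otherwise.}\end{cases}
$$
Both expressions are non-positive. If $X/K\notin\bar Q_6$, then \eqref{eq:three} is $O(N^2K^{-2})$. This proves \eqref{eq:hat} for $\hat h_1$.

Moreover, $\partial_y\hat\Phi^\pm\leq Y_1:=3\delta^4+\delta^7$. Indeed, $\partial_yW^\pm=3\delta^4+\delta^7\partial_y\bar B_7$ for $(s,y)\in\bar Q_7$, and $\partial_yW^\pm\leq3\delta^4+O(\delta^8N)$ elsewhere.

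\step 3 Closing the gap between $\hat\Phi^-$ and $\hat\Phi^+$.

For $(s,X,y)\in Q_8$ we have $\hat\Phi^\pm=\varphi+Y_1y\pm\delta^{10}\psi_0$. On this cube we redefine
$$
\hat\Phi^\pm:=\varphi+Y_1y\pm\delta^{10}(1-\chi_8)\psi_0+\delta^9B_9,
$$
with $\chi_8$ and $B_9$ evaluated at $(s,X,y)$. Here $H(\nabla\varphi)\leq\frac12$, and therefore $A>1$. Near the relevant gradients we thus have $\hat h_1=(1-\delta^{12})H(P)+\delta^8\hat Y+{\rm const}$. It follows that
$$
|\mathcal E_{\hat h_1}[\hat\Phi^\pm]|=O(\delta^9)\leq\e=N^{-1}\partial_{\hat Y}\hat h_1,
$$
so \eqref{eq:hat} still holds. Now $\partial_y\hat\Phi^\pm\leq Y_2:=Y_1+\delta^9$ everywhere, and $\hat\Phi^\pm=\varphi+Y_2y$ for $(s,X,y)\in Q_{10}$.

\step 4 Flattening the integrand.

We rescale once more, by
\begin{align*}
\hat\Phi^\pm&=Y_2y+\mu^2\tilde\Phi(s,Z,y),\qquad Z:=X/\mu,\\
\hat h(\mu\tilde P,Y_2+\mu^2\tilde Y)&=\hat h_1(0,Y_2)+\delta^8\mu^2\tilde Y+(1-\delta^{12})\mu^2\tilde h(\tilde P,\tilde Y).
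\end{align*}
Then $\mathcal E_{\hat h}[\hat\Phi^\pm]=(1-\delta^{12})\mathcal E_{\tilde h}[\tilde\Phi]$. Let $\tilde h_1$ correspond to $\hat h_1$ in this way. We have $\partial_{\tilde Y}\tilde h_1\leq0$ and $\tilde h_1\geq\mu^{-2}H_N(\mu\tilde P)$, with equality in the latter if $|\tilde P|\leq10$ and $\tilde Y\geq-1$. By \eqref{eq:saddle2}, $\mu^{-2}H_N(\mu\tilde P)=\frac12|\tilde P|^2+O(\mu)$ in $C^2(\{|\tilde P|\leq10\})$. By convexity, this function is at least $4|\tilde P|$ for $|\tilde P|\geq10$.

Let $J\in C^\infty(\R)$ be even with $J(0)=0$, $0\leq J''\leq1$ and $J'''=O(\frac1\mu)$, such that $J''=0$ on $[0,\mu]\cup[2,\infty)$ and $J''=1$ on $[2\mu,1]$. Then $J(t)\leq\min\{\frac12t^2,2|t|\}$, and $J'(t)=t+O(\mu)$ on $[-1,1]$. The final integrand is defined by
$$
\tilde h:=\tilde h_1\vee_{\e^4}\tilde h_2,\qquad\tilde h_2:=J(\tilde P_2)+J(\tilde P_3)+4\e^2\tilde Y-\e^4.
$$
The above bounds show that $\tilde h_2\leq\tilde h_1$ for $\tilde Y\leq0$, so that $\hat h=\hat h_1$ for $\hat Y\leq Y_2$. They also show that $\tilde h_2\geq\tilde h_1+\e^4$ on
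\begin{equation}\label{eq:flat}
\big\{|\tilde P|\leq\mu,\ \tilde Y\geq\tfrac34\e^2\big\}.
\end{equation}
On this set $\tilde h$ is affine, and $\partial_{\tilde Y}\tilde h$ takes its maximal value $4\e^2$. The corresponding value of $\partial_Yh$ is
$$
\Sigma:=N^5+K\big(\delta^8+4\e^2(1-\delta^{12})\big).
$$

For $(s,Z,y)\in Q_{10}$ we now redefine $\tilde\Phi:=\mu^{-2}\varphi(\mu Z)+\e^2B_{10}(s,Z,y)$. Then $\tilde\Phi=Z_2Z_3+O(\e^2)$ in $C^2$. We evaluate $\mathcal E_{\tilde h}[\tilde\Phi]$ by means of \eqref{eq:smax}. The Hessians of $\tilde h_1$ and $\tilde h_2$ are bounded and diagonal up to $O(\mu)$, so they contribute $O(\e^2)$. Since $\partial\tilde h_2-\partial\tilde h_1=(O(\mu),O(\mu),4\e^2)$, the last term in \eqref{eq:smax} contributes
$$
\e^{-4}\,O(\mu^2+\mu\e^4+\e^6)=O(\e^2).
$$
Thus $|\mathcal E_{\hat h}[\hat\Phi^\pm]|\leq\e$ on this cube. There we also have $\partial_{\hat Y}\hat h\geq\delta^8$, and \eqref{eq:hat} follows.

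\step 5 Removing the saddle, and conclusion.

Let $Z':=Z/\mu^2$. For $(s,Z',y)\in Q_{11}$ we have $\tilde\Phi=\e^2y+\mu^4\check\varphi(Z')$, where $\check\varphi:=\mu^{-6}\varphi(\mu^3\cdot)=O(1)$ in $C^3$. On this cube we replace $\check\varphi$ by $(1-\chi_{11})\check\varphi+NB_{12}$, with $\chi_{11}$ and $B_{12}$ evaluated at $(s,Z',y)$. The gradient of $\tilde\Phi$ stays in the interior of \eqref{eq:flat}, so that $\mathcal E_h[\Phi^\pm]=0$ there. This completes the definition of $\Phi^\pm$ and the proof of (iv).

Property (ii) holds with $r:=\mu^4$ and $b:=2N^3+K^{-1}(Y_2+\mu^2\e^2+N\mu^6)$. Property (i) and the derivative bounds in (iii) can be read off from the formulas, since $\delta,\e,\mu\approx1$. If $(s,Z',y)\in Q_{12}$, the last two claims in (iii) follow from \eqref{eq:B}. At all other points $b-\partial_y\Phi^\pm\geq\mu^6K^{-1}$. The derivatives of $\Phi^\pm-\Phi_1$ with respect to $s$ and $y$ are $O(K^{-1})$, and so \eqref{eq:Phi1} yields
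\[
|\partial_s\Phi^\pm|\leq3(b-\partial_y\Phi^\pm)+O(K^{-1})\lesssim b-\partial_y\Phi^\pm.\qedhere
\]
\end{proof}

\section{Iteration and proof of Proposition~\ref{P:1}}

We call $(G,V^-,V^+)$ an \emph{admissible triple} if $G:\R^4\to[0,\infty)$ is smooth and convex with $\partial_4G\geq0$, the functions $V^-\leq V^+$ are smooth on $\R^4$, and $\pm\divv\partial G(\nabla V^\pm)\leq\partial_4G(\nabla V^\pm)$. Set $z_0:=\nabla V^+(0)$ and $D:=\partial_4G(z_0)$, and suppose $D\geq1$. Given $a>0$ and $\ell={\rm diag}(\ell_1,\dots,\ell_4)$ with $0<\ell_i\leq\ell_4\leq1$, we introduce the normalized functions
\begin{equation}\label{eq:norm}
v^\pm(\xi):=\frac{V^\pm(\ell\xi)-z_0\cdot\ell\xi}a,\qquad g(\zeta):=\frac{G(z_0+a\ell^{-1}\zeta)-G(z_0)-\partial G(z_0)\cdot a\ell^{-1}\zeta}{aD}\geq0.
\end{equation}
Then $\partial_iG=\partial_iG(z_0)+D\ell_i\partial_ig$, and the differential inequality becomes
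\begin{equation}\label{eq:adm}
\pm\divv\partial g(\nabla v^\pm)\leq1+\ell_4\partial_4g(\nabla v^\pm).
\end{equation}

\begin{definition}
The pair $(\ell,a)$ is an $N$-cell of the triple if
\begin{itemize}
\item[(C1)] $v^\pm=0$ on $Q$ and $g=0$ on $Q$;
\item[(C2)] $\ell_4\geq\frac1N$, and $\partial_4g\leq0$ and $|\partial g|\leq N$ on $\R^4$;
\item[(C3)] $\partial_4v^\pm\leq0$ and $|\nabla v^\pm|\leq N(1-\partial_4v^\pm)$ on $\R^4$.
\end{itemize}
The cell is called
\begin{itemize}
\item \emph{sharp} if $\nabla v^\pm$ takes values in the cone $\mathcal C:=\{2|\zeta'|\leq-\zeta_4\}$;
\item \emph{long} if $g=0$ on $Q+[0,K^{3/4}]e_1$;
\item \emph{wide} if $g=0$ on $Q+\{N|\bar\zeta|\leq\zeta_1\leq K^{2/3}\}$.
\end{itemize}
\end{definition}

Since $g\geq0$ and $\partial_4g\leq0$, the zero set of $g$ is invariant under translations by positive multiples of $e_4$. If $a$ is divided by $\lambda\geq1$, an $N$-cell becomes a $\lambda N$-cell, while a sharp $N$-cell remains a sharp $N$-cell.

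A \emph{modification} in the cell is a new admissible triple which, under the same changes of variables \eqref{eq:norm}, corresponds to functions $g_\new$ and $v_\new^\pm$ with the following properties.
\begin{itemize}
\item[(M1)] $v_\new^\pm=v^\pm$ outside $Q$. In $Q$ we have $|v_\new^\pm|\leq1$ and $\partial_4g_\new(\nabla v_\new^\pm)\geq0$.
\item[(M2)] $g_\new\geq g$, with equality near $\mathcal C$ and near every value of $\nabla v^\pm$.
\end{itemize}
By (M2), inequality \eqref{eq:adm} has to be checked only in $Q$. Quantities belonging to a cell of the new triple are marked with a tilde. With $\zeta^0:=\nabla v_\new^\pm(0)$, the two normalizations are related by
\begin{equation}\label{eq:change}
\zeta_i-\zeta_i^0=\frac{\tilde a\,\ell_i}{a\,\tilde\ell_i}\,\tilde\zeta_i,\qquad\partial_i\tilde g(\tilde\zeta)=\frac{D\ell_i}{\tilde D\tilde\ell_i}\big(\partial_ig_\new(\zeta)-\partial_ig_\new(\zeta^0)\big).
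\end{equation}

\begin{lemma}\label{L:sharp}
In every $N$-cell there is a modification, with $v_\new^\pm=B$ in $Q$, which has a sharp $\tilde N$-cell with $\tilde N\approx1$, $\tilde\ell_i\approx\ell_i$, $\tilde a\approx a$ and $D\leq\tilde D\leq2D$. If the given cell is long, then the new cell is wide.
\end{lemma}

\begin{proof}
We set
$$
v_\new^\pm:=v^\pm+B,\qquad g_\new:=g\vee_{\frac1{8N}}L,\qquad L(\zeta):=\frac1N\Big(\zeta_4+\frac{\zeta_1}{4N}-\frac12\Big).
$$
By (C3), $L\leq-\frac1{4N}$ on $\mathcal C$ and at the values of $\nabla v^\pm$, which gives (M2). On the cube $Q$, which contains the values of $\nabla B$, we have $g=0$. There $\partial^2g_\new=O(\frac1N)$ and $\partial_4g_\new\geq0$, which gives \eqref{eq:adm} and (M1). The gradient of $g_\new$ is a convex combination of $\partial g$ and $\partial L$. Hence $\partial_4G\geq0$ is preserved, $|\partial g_\new|\leq N$ and $\partial_4g_\new\leq\frac1N$.

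On $e_4+\frac18Q$ we have $g=0$ and $L\geq\frac1{8N}$, so that $g_\new-L$ is constant. If the cell is long, then $g_\new-L$ is constant on the larger set of all points
$$
e_4+\zeta^a+\zeta^b,\qquad\zeta^a\in\tfrac18Q,\qquad4N^3|\bar\zeta^b|\leq\zeta_1^b\leq K^{3/4}.
$$
Indeed, at such a point $g\leq N|\bar\zeta^b|\leq\frac{\zeta_1^b}{4N^2}\leq L-\frac1{8N}$.

We choose $\tilde\ell_i:=N^{-2}\ell_i$ for $i\leq3$, $\tilde\ell_4:=\frac1{20}\ell_4$ and $\tilde a:=N^{-3}a$. Then $\zeta-e_4=(N^{-1}\tilde\zeta',20N^{-3}\tilde\zeta_4)$. By (C3) and \eqref{eq:B}, all values of $\nabla v_\new^\pm$ satisfy $|\zeta'|\leq N(1-\zeta_4)$, that is, $|\tilde\zeta'|\leq-\frac{20}N\tilde\zeta_4$. So the new cell is sharp. The remaining claims follow from \eqref{eq:change}.
\end{proof}

The next lemma contains the two operations described in the introduction.

\begin{lemma}\label{L:step}
Let $(\ell,a)$ be a sharp $N$-cell. Suppose that $T=1$, or that $T=K^{1/2}$ and the cell is wide. Then there is a modification, with $|\nabla^jv_\new^\pm|\lesssim K^j$ in $Q$ for $j=1,2,3$, which has an $\tilde N$-cell with $\tilde N\approx1$ and
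\begin{equation}\label{eq:step}
\tilde\ell_1\approx\frac{\ell_1}T,\qquad\tilde\ell_2\approx\frac{\ell_2}K,\qquad\tilde\ell_3\approx\frac{\ell_3}K,\qquad\tilde\ell_4\approx\ell_4,\qquad\tilde a\approx\frac TKa,\qquad\tilde D\approx KD.
\end{equation}
If $T=1$, then the new cell is long.
\end{lemma}

\begin{proof}
Let $h,\Phi^\pm,b,\Sigma,r$ be as in Lemma~\ref{L:block}. Let $\beta:=N^{-C}\leq r$ with a sufficiently large absolute constant $C$, and let $\lambda:=\beta^3$. In both cases we take
$$
\tilde\ell:=\lambda\,{\rm diag}\Big(\frac{\ell_1}T,\frac{\ell_2}K,\frac{\ell_3}K,\ell_4\Big),\qquad\tilde a:=\lambda^2\frac TKa,
$$
so that
\begin{equation}\label{eq:zeta}
\zeta-\zeta^0=\lambda\Big(\frac{T^2}K\tilde\zeta_1,\ T\tilde\zeta_2,\ T\tilde\zeta_3,\ \frac TK\tilde\zeta_4\Big).
\end{equation}

\step 1 Reduction.

We shall find a convex function $\Gamma\geq0$ on $\R^4$ and smooth functions $\phi^-\leq\phi^+$, supported in the interior of $Q$, with $|\phi^\pm|\leq1$ and $|\nabla^j\phi^\pm|\lesssim K^j$ for $j=1,2,3$. With $v_\new^\pm:=v^\pm+\phi^\pm$, they will have the following properties.
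\begin{itemize}
\item[(A)] $\Gamma=0$ on $\{\zeta_4+2|\zeta'|\leq\beta\}$. Almost everywhere, $|\partial_1\Gamma|\lesssim K/T$, $|\partial_2\Gamma|+|\partial_3\Gamma|\lesssim1$ and $0\leq\partial_4\Gamma\leq\Sigma$.
\item[(B)] The values of $\nabla\phi^\pm$ lie in $\{g=0\}$. In their $K^{-2}$-neighborhood, $\Gamma$ is smooth with $|\partial^2\Gamma|+|\partial^3\Gamma|\lesssim K^3$. Moreover,
$$
\pm\divv\partial\Gamma(\nabla\phi^\pm)\leq N^{14}+N^{-1}\partial_4\Gamma(\nabla\phi^\pm).
$$
\item[(C)] $\phi^\pm=\zeta^0\cdot\xi$ on $\ell^{-1}\tilde\ell Q$. On the set given by \eqref{eq:zeta} with $\tilde\zeta\in2Q$, we have $g=0$, and $\Gamma$ is affine with $\partial_4\Gamma=\Sigma$.
\item[(D)] All values $\zeta$ of $\nabla v_\new^\pm$ satisfy $T^{-1}|\zeta_1-\zeta_1^0|\lesssim\zeta_4^0-\zeta_4$ and $|\zeta_2-\zeta_2^0|+|\zeta_3-\zeta_3^0|\lesssim T+\zeta_4^0-\zeta_4$.
\end{itemize}
Given these, let $\Gamma_*$ be the mollification of $\Gamma$ with an even kernel at scale $K^{-20}$, and set $g_\new:=g+\beta\Gamma_*$. Property (M2) follows from (A), because the cell is sharp. The convex set $\{g=0\}$ has interior points, so all derivatives of $g$ vanish on it. The mollification changes both sides of the inequality in (B) by less than one. Multiplying that inequality by $\beta$ and using $\ell_4\geq\frac1N$, we obtain \eqref{eq:adm} in $Q$. Property (M1) is clear.

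By (C), the new cell satisfies (C1), and $\tilde D=D(1+\ell_4\beta\Sigma)\approx KD$. Property (C2) follows from (A) and \eqref{eq:change}, and (C3) follows from (D) and \eqref{eq:zeta}.

\step 2 The case $T=1$.

We take $\phi^\pm:=\beta\Phi^\pm$ and $\Gamma(\zeta):=\beta h(\bar\zeta/\beta)$, so that $\zeta^0=\beta be_4$. Properties (A)--(D) are immediate from Lemma~\ref{L:block} and the sharpness of the cell. The new cell is long by \eqref{eq:zeta}, since $\Gamma$ does not depend on $\zeta_1$ and $g=0$ on $Q$.

\step 3 The case $T=K^{1/2}$.

\substep{3.1} The barriers.

Let $\alpha:=\beta(b-\frac1T)$ and $k:=\beta^2k_{T-1}(\cdot/\beta^2)$, see \eqref{eq:k}. Since $\beta|\partial_s\Phi^\pm|\leq\frac12$, the equation
$$
S^\pm=\xi_1-\alpha\xi_4+\beta\Phi^\pm(S^\pm,\bar\xi)
$$
defines smooth functions $S^-\leq S^+$ with $|\nabla^jS^\pm|\lesssim K^{j-1}$ for $j=1,2,3$. We set
$$
\phi^\pm:=\beta\Phi^\pm(S^\pm,\bar\xi)+\varrho(\bar\xi)k(S^\pm)=S^\pm+\varrho(\bar\xi)k(S^\pm)-\xi_1+\alpha\xi_4.
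$$
The first expression shows that $\phi^\pm$ has the required support and bounds. The second is increasing in $S^\pm$, so $\phi^-\leq\phi^+$. From now on we drop the index $\pm$.

For $\zeta\in\R^4$ with $\zeta_1>-1$ we introduce
$$
w:=1+\zeta_1,\qquad\pi=(P,Y):=\frac1{\beta w}(\zeta_2,\ \zeta_3,\ \zeta_4+\alpha\zeta_1).
$$
Let $\zeta=\nabla\phi(\xi)$. If $\bar\xi\in[-\frac12,\frac12]^3$, then $\varrho=1$ near $\bar\xi$, and implicit differentiation gives
\begin{equation}\label{eq:inner}
w=\frac{1+k'(S)}{1-\beta\partial_s\Phi}\in[\tfrac13,2T],\qquad\pi=(\bar\nabla\Phi)(S,\bar\xi).
\end{equation}
Otherwise $S=\xi_1-\alpha\xi_4$ near $\xi$, and
\begin{equation}\label{eq:outer}
w=1+\varrho k'\in[\tfrac12,T],\qquad\pi=\frac{k\nabla\varrho}{\beta w}=O(\beta).
\end{equation}
In both cases $N|\bar\zeta|\leq w$. Since the cell is wide, $g(\zeta)=0$.

\substep{3.2} The integrand, and proof of (A) and (B).

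Let $\mathcal Z:=\{|P|\leq N^4,\ -N^4\leq Y\leq b+\frac1K\}$. For $\pi_0\in\mathcal Z$ we write $\sigma=(\sigma_2,\sigma_3,\sigma_4):=\partial h(\pi_0)$ and $h^*:=\sigma\cdot\pi_0-h(\pi_0)$. We define
$$
\Gamma(\zeta):=\sup_{\pi_0\in\mathcal Z}\big[\sigma\cdot\bar\zeta+\alpha\sigma_4\zeta_1-\beta(1+\zeta_1)h^*\big].
$$
This function is convex, and the choice $\pi_0=0$ shows $\Gamma\geq0$. By the convexity of $h$,
\begin{equation}\label{eq:persp}
\Gamma(\zeta)=\beta w\,h(\pi)\qquad\mbox{if }w>0\mbox{ and }\pi\in\mathcal Z.
\end{equation}
Since $h$ is non-negative and vanishes on $\{Y\leq1-|P|\}$, we have $|(\sigma_2,\sigma_3)|\leq\sigma_4\leq h^*\leq2N^4\sigma_4$. Each of the affine functions in the supremum is therefore at most $\sigma_4(\zeta_4+2|\zeta'|-\beta)$. Its derivative with respect to $\zeta_1$ is
$$
\alpha\sigma_4-\beta h^*=\beta\big[h(\pi_0)+\sigma\cdot((0,b)-\pi_0)\big]-\beta\sigma_4/T.
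$$
The square bracket is at most $h(0,b)\lesssim1$ and at least $-N^4|(\sigma_2,\sigma_3)|-\Sigma/K$, so its modulus is $\lesssim1$. This proves (A).

The values of $\pi$ in \eqref{eq:inner} and \eqref{eq:outer} have distance at least $\frac1K$ from the complement of $\mathcal Z$. So the smoothness claim in (B) follows from \eqref{eq:persp}. In the case \eqref{eq:outer}, $\Gamma$ vanishes near $\nabla\phi$. In the case \eqref{eq:inner} we have $\partial\Gamma(\nabla\phi)=(\alpha\sigma_4-\beta h^*,\sigma)$, where $\sigma$ and $h^*$ are taken at $\pi_0=\pi=\bar\nabla\Phi(s,\bar\xi)$ and $s=S(\xi)$. By the chain rule,
$$
\divv\partial\Gamma(\nabla\phi)=\mathcal E_h[\Phi](S,\bar\xi)+\partial_s\sigma\cdot\big(\bar\nabla S+\alpha\,\partial_1S\,(0,0,1)\big)-\beta\,\partial_sh^*\,\partial_1S.
$$
We have $\bar\nabla S+\alpha\,\partial_1S\,(0,0,1)=\beta\,\partial_1S\,\pi$ and $\partial_sh^*=\pi\cdot\partial_s\sigma$, so the last two terms cancel. Thus (B) follows from Lemma~\ref{L:block}(iv).

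\substep{3.3} Proof of (C) and (D).

On $\ell^{-1}\tilde\ell Q$ we have $S=\xi_1+\frac\beta T\xi_4$ and $k(S)=(T-1)S$. Hence $\phi$ is linear there, with gradient $\zeta^0=(T-1,0,0,\alpha+\beta)$. For every $\zeta$ with $w>0$,
\begin{equation}\label{eq:id}
\zeta_1-\zeta_1^0=w-T,\qquad\zeta_4^0-\zeta_4=\beta w(b-Y)-\frac\beta T(w-T).
\end{equation}
If $\tilde\zeta\in2Q$, then \eqref{eq:zeta} and \eqref{eq:id} give $|w-T|\leq1$, $P=O(\beta^2)$ and $Y-b=O(\beta^2/K)$. So (C) follows from \eqref{eq:persp}, Lemma~\ref{L:block}(ii) and the wideness of the cell.

Outside $Q$ the values of $\nabla v_\new$ lie in $\mathcal C$, and (D) holds because $\zeta_4^0\geq\beta$. Inside $Q$ we have $|(\zeta_2,\zeta_3)|=\beta w|P|\lesssim T$, and we claim that
$$
\zeta_4^0-\zeta_4\geq\frac\beta T|w-T|.
$$
For $w\leq T$ this follows from \eqref{eq:id} and $Y\leq b$. If $w>T$, we are in the case \eqref{eq:inner}. Lemma~\ref{L:block}(iii) and the choice of $\beta$ then yield
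$$
w-T\leq w-(1+k')=\beta w\,\partial_s\Phi\leq\tfrac12w(b-Y),
$$
and the claim follows again from \eqref{eq:id}. This proves (D).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:1}]
\step 1 One generation.

Let $t$ be large. We say that an admissible triple is \emph{in state $(t,N)$} if it has an $N$-cell with $\ell_i,a\in[\frac1N,1]$, and if
$$
t^p\leq N,\qquad z_0\cdot e_4=t,\qquad|z_0'|\leq\sqrt t,\qquad|\partial^jG|\leq N\quad(j=1,2,3).
$$
In particular $1\leq D\leq N$. We claim that there are absolute constants $\gamma\in(0,\frac12)$ and $c_2\geq1$ with the following property. Let $K$ be large, $N=K^\gamma$ and $t_*:=K^{1/(4p)}\geq t^2$. Then a triple in state $(t,N)$ can be turned into a triple in state $(t_*,K^{c_2})$ by a fixed number of modifications. On the original box $\ell Q$, the new barriers $V=V^\pm$ satisfy \eqref{eq:barrier} and
\begin{equation}\label{eq:gen}
\partial_4V\geq\tfrac t2,\qquad|\nabla V|\leq2\partial_4V,\qquad|\nabla^jV|\leq K^{c_2}\quad(j=2,3).
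\end{equation}
Moreover, $G$ is unchanged on $\{|z|\leq\frac t4\}$.

We will apply Lemmas~\ref{L:sharp} and \ref{L:step} a fixed number of times. Each application replaces the constant of the cell by an absolute power of it, and the next lemma is then used with the corresponding multiple of $\gamma$. We fix $\gamma$ so small that all these multiples are at most $\gamma_0$.

\substep{1.1} Increasing $aD$.

We first decrease $a$ to $N^{-6}$ and apply Lemma~\ref{L:sharp}. In the modified box, $|\nabla V-z_0|\leq1$ and $|\nabla V|^p|\nabla^2V|\leq t^{2p}\,O(N^{-4})\leq1$. The new cell is sharp, so we may decrease $a$ to $K^{-3}$. Now
$$
s_i:=\frac a{\ell_i}\approx K^{-3}\quad(i=1,2,3),\qquad E:=aD\approx K^{-3}.
$$
A \emph{cycle} consists of four applications of Lemma~\ref{L:step}, each preceded by Lemma~\ref{L:sharp}. In the first three we take $T=1$, and the role of the first coordinate is played by $x_3$, $x_2$ and $x_1$, in this order. The resulting cell is long, and Lemma~\ref{L:sharp} makes it wide. In the fourth application we can therefore take $T=K^{1/2}$. By \eqref{eq:step}, and up to factors $\approx1$, the four applications multiply $(s_1,s_2,s_3,E)$ by
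$$
(1,1,K^{-1},1),\qquad(1,K^{-1},1,1),\qquad(K^{-1},1,1,1),\qquad(1,K^{1/2},K^{1/2},K^{1/2}).
$$
We perform eight cycles. All cells which occur have $\frac a{\ell_4}\leq s:=\max_is_i\lesssim K^{-3}$ and $E\gtrsim K^{-3}$, and the last one has $E\approx K$. In each modified box,
$$
|\nabla V-z_0|\lesssim Ks\lesssim K^{-2},\qquad|\nabla V|^p|\nabla^2V|\lesssim K^2\,\frac{s^2}a=\frac{K^2s^2}E\,D\lesssim\frac DK.
$$
By (M1) we have $\partial_4G(\nabla V)\geq D\geq1$ there, so \eqref{eq:barrier} holds.

\substep{1.2} Increasing the gradient.

In the last cell let $R:=(t_*-z_0\cdot e_4)\ell_4/a\geq1$. We set $g_\new:=g$ and $v_\new^\pm:=v^\pm+\varrho(\xi')k_R(\xi_4)$. In $Q$, the gradient of $v_\new^\pm$ lies in $Q+[0,\infty)e_4\subset\{g=0\}$, so this is a modification. By \eqref{eq:k} and $2^p\leq N$, we have in the modified box
$$
|\nabla V|^p|\nabla^2V|\lesssim\frac{t_*^{p+2}}a\leq\frac{K^{3/4}}E\,D\lesssim K^{-1/4}D.
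$$
So \eqref{eq:barrier} holds there as well. The new value of $z_0\cdot e_4$ is $t_*$. For the pair $(\frac\ell{20R},\frac a{20R})$, the relations \eqref{eq:change} read $\zeta-Re_4=\tilde\zeta$ and $\partial\tilde g=20R\,\partial g$. This pair is thus a cell whose constant is bounded by an absolute power of $K$.

In every modification, all parameters lie between two absolute powers of $K$. The integrand is changed only by adding a mollified Lipschitz function or by taking a smooth maximum with an affine function. Hence there is an absolute constant $c_2$ such that $K^{c_2}$ bounds the constant of the final cell, its parameters $\ell_i^{-1}$ and $a^{-1}$, the derivatives of $G$ of order one to three, and the derivatives of $V^\pm$ of order two and three in the original box.

Each modification changes $\nabla V$ by at most one, except that the last may increase $\partial_4V$ further. As $t$ is large, this gives \eqref{eq:gen} and $|z_0'|\leq\sqrt{t_*}$ for the final triple. It also shows that at every stage $z-z_0\in\mathcal C$ for $|z|\leq\frac t4$. Since $\ell_i\leq\ell_4$, we have $\ell\,\mathcal C\subset\mathcal C$. So $G$ is unchanged at these points by (M2), and the claim is proved.

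\step 2 Conclusion.

Let $\Theta:=c_2/\gamma\geq2$, and set
$$
t_{k+1}:=t_k^\Theta,\qquad K_k:=t_k^{4p\Theta},\qquad N_k:=K_k^\gamma,\qquad m:=4\Theta c_2\,p.
$$
Then $t_{k+1}=K_k^{1/(4p)}$ and $N_{k+1}=K_k^{c_2}=t_k^m$. The triple $G_0(z):=\Psi(z_4)$, $V_0^\pm(x):=t_0x_4$ is in state $(t_0,N_0)$, with $\ell={\rm Id}$ and $a=1$. Step~1 produces triples $(G_k,V_k^-,V_k^+)$ in state $(t_k,N_k)$. Let $U_k:=\ell Q$ and $r_k:=\ell_4\geq N_k^{-1}\geq t_k^{-m}$ refer to their cells.

On $\{|z|\leq\frac{t_k}4\}$ we have $G_j=G_k$ for all $j\geq k$. So $G:=\lim G_k$ is smooth and convex, and it satisfies (a). A modification does not remove any value of $\nabla V^\pm$. By (M2), $G$ therefore agrees with $G_k$ near every value of $\nabla V_k^\pm$, and (b) follows from Step~1. Finally, each modification changes $V^\pm$ by at most $a\leq\ell_4$, and after each modification $\ell_4$ is at least halved. This gives $r_k\downarrow0$ and (c).
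\end{proof}

\section{Proof of Theorem~\ref{T:1}}

\begin{proof}[Proof of Theorem~\ref{T:1}]
Let $m,G,V_k^\pm,t_k,r_k,U_k$ be as in Proposition~\ref{P:1}. We prove the theorem with $c_0:=10c_1$, so that $q\geq10m$. Points of $\R^n$ are written as $x=(\hat x,x'')\in\R^4\times\R^{n-4}$.

\step 1 The integrand.

Let $\omega:\R\to(0,\infty)$ be smooth and convex, affine on $(-\infty,0]$, and such that $\omega(\tau)=\tau^{-7m}$ for $\tau\geq1$. We define
$$
F(z):=G(z^\sharp)+(1+|z|^2)^\frac p2,\qquad z^\sharp:=(z_1,z_2,z_3,z_4+\kappa(z)),\qquad\kappa(z):=\big(z_5^2+\omega(z_4)^2\big)^\frac12.
$$
The function $\kappa$ is smooth and convex, and $G$ is convex and non-decreasing in its last variable. Hence $G(z^\sharp)$ is smooth, convex and non-negative, and the lower bounds in Assumption~\ref{ass} hold. Moreover, $\partial\kappa$ is bounded and $|\partial^2\kappa(z)|\leq c(1+|z|)^{7m}$. With Proposition~\ref{P:1}(a) we obtain
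$$
F(z)\leq c(1+|z|)^{m+1},\qquad|\partial^2F(z)|\leq c(1+|z|)^{8m}.
$$
So $F$ satisfies Assumption~\ref{ass}.

\step 2 Sub- and supersolutions.

We claim that for suitable $t_0$ and $L\geq1$, depending only on $n$ and $p$, the functions
$$
w_k^\pm(x):=V_k^\pm(\hat x)\pm\omega\big(\partial_4V_k^\pm(\hat x)\big)(1-Lx_5^2)
$$
satisfy
\begin{equation}\label{eq:super}
w_k^-\leq w_k^+\quad\mbox{and}\quad\pm\divv\partial F(\nabla w_k^\pm)\leq0\qquad\mbox{in }\{|x_5|\leq\tfrac1{2L}\}.
\end{equation}
The ordering is clear. We write $V=V_k^\pm$, $w=w_k^\pm$, $\tau=\partial_4V$ and $z=\nabla w$, and we set $\e:=\tau^{-7m}$ and $M:=\tau^{2m}$. In this step, $O(\cdot)$ depends only on $n$ and $p$.

If $t_0$ is large, Proposition~\ref{P:1} shows that $M$ bounds $\tau^p$, $\nabla^2V$ and $\nabla^3V$, as well as the derivatives of $G$ of order one to three in the unit ball around $\nabla V$. Hence $\nabla\e=O(\e M)$ and $\nabla^2\e=O(\e M^2)$. For $i,j\leq4$ we obtain
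\begin{gather*}
|z_5|\leq\e,\qquad z_i-\partial_iV=O(\e M),\\
\partial_{ij}w-\partial_{ij}V=O(\e M^2),\qquad\partial_{i5}w=O(\e M),\qquad\partial_{55}w=\mp2L\e.
\end{gather*}
Note that $\e M^3=\tau^{-m}$. For large $t_0$ it follows that $\frac\e2\leq\omega(z_4)\leq2\e$, that $z^\sharp-\nabla V=O(\e M)$, and that $\partial_4G(z^\sharp)\geq\frac12\partial_4G(\nabla V)$. At the point $z$, the derivatives $\partial_4\kappa$ and $\partial_{44}\kappa$ are $O(\e)$, the derivatives $\partial_5\kappa$ and $\partial_{45}\kappa$ are $O(1)$, and $\partial_{55}\kappa=\omega^2\kappa^{-3}\geq\frac1{6\e}$. In particular,
$$
\partial_{55}F(z)\geq\partial_4G(z^\sharp)\,\partial_{55}\kappa(z)\geq\frac{\partial_4G(\nabla V)}{12\e}.
$$
We now expand $\divv\partial F(\nabla w)=\sum_{i,j\leq5}\partial_{ij}F(z)\,\partial_{ij}w$ and obtain
$$
\pm\divv\partial F(\nabla w)\leq\pm\divv\partial G(\nabla V)+O\big(|\nabla V|^p|\nabla^2V|\big)+O(\e M^3)-\frac L6\,\partial_4G(\nabla V).
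$$
By \eqref{eq:barrier}, the right-hand side is negative if $L$ is large. This proves \eqref{eq:super}.

\step 3 The minimizer.

Let $\Omega$ be the ball of radius $\frac1{4L}$ around the origin. Since $\omega(t_k/2)\leq r_k$, Proposition~\ref{P:1}(c) gives
\begin{equation}\label{eq:cauchy}
|w_j^+-w_k^+|\leq3r_k\qquad\mbox{in $2\Omega$ for all }j\geq k.
\end{equation}
Thus $w_j^+$ converges uniformly in $2\Omega$ to a function $w_\infty$, and $|w_j^+|\leq A$ in $2\Omega$ for some $A$ independent of $j$.

We check that $w_\infty$ has finite energy. Let $\eta:=\eta_0^q$, where $\eta_0\in C_c^\infty(2\Omega;[0,1])$ equals one on $\Omega$. On $\{\eta>0\}$ we set $\xi_j:=(A-w_j^+)\nabla\eta/\eta$. By convexity, and by testing \eqref{eq:super} with $(A-w_j^+)\eta\geq0$,
$$
\int\eta\big(F(\nabla w_j^+)-F(\xi_j)\big)\,dx\leq\int\eta\,\partial F(\nabla w_j^+)\cdot(\nabla w_j^+-\xi_j)\,dx\leq0.
$$
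The $q$-growth of $F$ shows that $\eta F(\xi_j)$ is bounded uniformly in $j$. By lower semicontinuity, $w_\infty\in W^{1,p}(\Omega)$ and $\mathcal F(w_\infty;\Omega)<\infty$. The direct method provides a minimizer $u$ of $\mathcal F(\cdot\,;\Omega)$ in $w_\infty+W_0^{1,p}(\Omega)$. Since $F(z)\geq|z|^p$, it is a local minimizer.

Next we show that for every $k$
\begin{equation}\label{eq:trap}
w_k^--3r_k\leq u\leq w_k^++3r_k\qquad\mbox{almost everywhere in }\Omega.
\end{equation}
Let $\bar w:=w_k^++3r_k$. By \eqref{eq:cauchy} we have $w_\infty\leq\bar w$, so that $(u-\bar w)_+\in W_0^{1,p}(\Omega)$. Comparing $u$ with $\min\{u,\bar w\}$ and using \eqref{eq:super}, we find
$$
\int_{\{u>\bar w\}}F(\nabla u)-F(\nabla\bar w)\,dx\leq0\leq\int_{\{u>\bar w\}}\partial F(\nabla\bar w)\cdot\nabla(u-\bar w)\,dx.
$$
The strict convexity of $F$ forces $\nabla(u-\bar w)_+=0$, that is, $u\leq\bar w$. The lower bound follows in the same way from $w_\infty\geq w_k^+-3r_k\geq w_k^--3r_k$. In particular, $u$ is bounded.

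\step 4 The singularity.

By \eqref{eq:trap} and Proposition~\ref{P:1}(c), we have $|u(x)-V_k^+(\hat x)|\leq4r_k$ for almost every $x\in\Omega$ with $\hat x\in U_k$. On $U_k$ the function $V_k^+$ is linear, with slope $t_k$ in the direction $e_4$. Hence, for almost every $x''$ with $(0,x'')\in\Omega$ and all large $k$,
$$
\operatorname*{ess\,osc}_{U_k}u(\cdot,x'')\geq2t_kr_k-8r_k\geq t_kr_k\geq r_k^{1-\frac1m}.
$$
The box $U_k$ has diameter at most $4r_k$, and $r_k\to0$. So $u(\cdot,x'')$ is not H\"older continuous with an exponent larger than $1-\frac1m$ in any neighborhood of $0\in\R^4$. Since $q\geq10m$, this excludes $u\in C^{0,1-\frac1q}(\Omega')$ for every set $\Omega'$ as in the theorem. It also excludes $u\in W^{1,q}(\Omega')$, because in that case almost every slice $u(\cdot,x'')$ would be locally of class $C^{0,1-\frac4q}$, by Fubini's theorem and Morrey's embedding.
\end{proof}

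\end{document}
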